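\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{ttc}{Topological Tverberg conjecture}

\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\title{On the topological Tverberg conjecture in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the topological Tverberg conjecture fails in $\R^4$. More generally, if $r$ is not a prime power, it fails for $r$ faces in every dimension exceeding the largest prime power dividing $r$. This disproves, for every such $r$, the conjecture of Blagojevi\'c, Frick, and Ziegler that no counterexample exists in dimension at most $r$.
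\end{abstract}

\maketitle

\section{Introduction}

A continuous map from a simplex to $\R^d$ is an \emph{almost $r$-embedding} if the images of $r$ pairwise disjoint faces never have a point in common. Tverberg's theorem \cite{Tv} says that no affine map on the simplex of dimension $(r-1)(d+1)$ has this property. In 1976, B\'ar\'any asked whether the map needs to be affine.

\begin{ttc}
For $r\geq 2$ and $d\geq1$, there is no almost $r$-embedding $\Delta^{(r-1)(d+1)}\to\R^d$.
\end{ttc}

The statement is true when $d=1$, and when $r$ is a prime \cite{BSS} or a prime power \cite{Oz,Vo}. For every other $r$ it is false in high dimensions. Counterexamples with $d\geq 3r+1$ were found in \cite{Fr,BFZ} by combining a theorem of \"Ozaydin \cite{Oz}, the $r$-fold Whitney trick of Mabillard and Wagner \cite{MW}, and a reduction also observed by Gromov \cite{Gr}. The range was enlarged to $d\geq 3r$ in \cite{MW} and to $d\geq 2r+1$ by Avvakumov, Mabillard, Skopenkov, and Wagner \cite{AMSW}, whose method also reaches $d=2r$ (see \cite[\S4]{BFZ}).

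The bound $2r$ is inherent in this approach, since the Whitney trick requires each of the $r$ faces to have codimension at least two; see \cite[\S1.2]{AMSW} for its failure in codimension one, and \cite{BFS} for its present scope. Accordingly, no counterexample has been known with $d<2r$, and the conjecture has been open in each dimension $2\leq d\leq 11$ \cite[\S1.1]{AMSW}. Blagojevi\'c, Frick, and Ziegler proposed that it is true whenever $d\leq r$ \cite[Conj.~5.5]{BFZ}. We show that it fails much earlier. Write $b(r)$ for the largest prime power dividing $r$.

\begin{theorem}\label{thm:main}
If $r$ is not a prime power and $d>b(r)$, then there is an almost $r$-embedding $\Delta^{(r-1)(d+1)}\to\R^d$. In particular, there is an almost $6$-embedding $\Delta^{25}\to\R^4$.
\end{theorem}

Thus, the topological Tverberg conjecture is false in every dimension $d\geq4$. It fails in $\R^5$ for $r=12$ as well, and in $\R^6$ for $r=10,15,20,30,60$. Taking $r=\mathrm{lcm}(1,\ldots,n)$ gives counterexamples with $d$ asymptotic to $\log r$. Since $b(r)\leq r/2$, the conjecture of Blagojevi\'c--Frick--Ziegler is false for every $r$ that is not a prime power.\footnote{That conjecture has a second clause, concerning $d>r$, which we do not settle. We also do not settle the range $2\leq d\leq b(r)$, which always includes $d=2$ and $d=3$.}

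Let $N_r(d)$ be the least $N$ for which there is no almost $r$-embedding $\Delta^N\to\R^d$. We will obtain Theorem \ref{thm:main} in the following quantitative form.

\begin{theorem}\label{thm:excess}
If $r$ is not a prime power, then
\[N_r(d)\geq (r-1)(d+1)+\left\lfloor\frac{d+1}{b(r)+2}\right\rfloor.\]
\end{theorem}

For comparison, the bound of Avvakumov, Karasev, and Skopenkov \cite{AKS} exceeds $(r-1)(d+1)$ by at most $(d-2r)/(r+1)$.

The idea behind these results comes from work of Knudsen and Weinberger on analog category \cite{KW}. For a group $G$ of order $r$, they ask how large $m$ must be for the skeleton $\Delta^G_{m-1}$ of the simplex spanned by $G$ to have a homotopy fixed point. Informally, this is the problem of choosing at most $m$ out of $r$ objects, continuously and symmetrically. Their answer is that the threshold is governed not by $r$ but by the order of the largest Sylow subgroup, which is $b(r)$. The reason is that each prime separately admits such a choice, and obstruction theory assembles the choices made at different primes.

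We apply this principle with $r$ disjoint faces as the objects. The choice must now be made by a single function, which sees only one face at a time. Let $K(r,m)$ be the join of $m+1$ copies of a set with $r$ elements, and let $\mu:K(r,m)\to\Delta^m$ record the join coordinates. We call a continuous function $H:K(r,m)\to\R$ a \emph{selector} if, on any $r$ points that have pairwise disjoint supports and lie in a single fiber of $\mu$, the maximum of $H$ is attained at most $m$ times.

\begin{theorem}\label{thm:selector}
For $r\geq2$ and $m\geq1$, the complex $K(r,m)$ admits a selector if and only if $m\geq b(r)$.
\end{theorem}

A selector yields a counterexample in $\R^{m+1}$ by an explicit formula (Section \ref{section:selectors}). Our main technical step is to show that the obstruction to a selector is detected by a diagram of skeleta of simplices (Section \ref{section:tame}), where it can be removed one prime at a time (Section \ref{section:proofs}). No Whitney trick is involved, and the construction uses nothing beyond general position and elementary homotopy theory.

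\subsection{Conventions}
We set $[r]=\{1,\ldots,r\}$. For a finite set $S$, we identify $\R^S$ with the space of functions on $S$, and $1_A$ is the indicator function of $A\subseteq S$; we abbreviate $1_{\{s\}}$ to $1_s$. The simplex $\Delta^S\subseteq\R^S$ is the convex hull of the $1_s$, its $n$-skeleton is $\Delta^S_n$, and $\Delta^N=\Delta^{\{0,\ldots,N\}}$. A \emph{maximizer} of a function on a finite set is an element at which its maximum is attained. If two functions have the same set of maximizers, then so does every convex combination of them. Maps of spaces are continuous, and homology is singular homology with integer coefficients.

\section{Selectors and almost embeddings}\label{section:selectors}

In this section we reduce the construction of counterexamples to the construction of selectors.

\begin{proposition}\label{prop:reduction}
If $1\leq m<r$ and $K(r,m)$ admits a selector, then there is an almost $r$-embedding $\Delta^{(r-1)(m+2)}\to\R^{m+1}$.
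\end{proposition}

We first fix notation for the rest of the paper. Let $C=\{0,\ldots,m\}$. For nonempty $J\subseteq C$, put $V_J=[r]^J$, and identify $x\in V_J$ with the subset $\{(j,x_j):j\in J\}$ of $C\times[r]$. These subsets are the faces of $K(r,m)\subseteq\Delta^{C\times[r]}$, and $\mu$ is the restriction of the linear map given by $\mu(t)_j=\sum_{i}t_{(j,i)}$.

\begin{definition}
A \emph{matching} in $V_J$ is a set of $r$ pairwise disjoint elements of $V_J$, or equivalently a partition of $J\times[r]$ into elements of $V_J$. A function $h\in\R^{V_J}$ is \emph{tame} if its restriction to every matching has at most $m$ maximizers. We write $X_J\subseteq\R^{V_J}$ for the space of tame functions.
\end{definition}

For nonempty $J'\subseteq J$, the coordinate projection $\rho:V_J\to V_{J'}$ carries each matching bijectively onto a matching. Pulling back functions therefore gives a map $\rho^*:X_{J'}\to X_J$.

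\begin{lemma}\label{lem:family}
Selectors on $K(r,m)$ correspond to families of maps $s_J:\Delta^J\to X_J$, indexed by the nonempty subsets $J\subseteq C$, such that
\begin{equation}\label{eq:compatible}
s_J|_{\Delta^{J'}}=\rho^*\circ s_{J'}\qquad\text{whenever }J'\subseteq J.
\end{equation}
\end{lemma}
\begin{proof}
The formula $s_J(y)(x)=H\big(\sum_{j\in J}y_j1_{(j,x_j)}\big)$ identifies continuous functions $H$ on $K(r,m)$ with families of maps $s_J:\Delta^J\to\R^{V_J}$ satisfying \eqref{eq:compatible}. If $y$ has support $J$, then the fiber of $K(r,m)$ over $y$ is a copy of $V_J$, and the sets of $r$ points with pairwise disjoint supports in this fiber are the matchings. Hence $H$ is a selector if and only if each $s_J$ takes tame values on the interior of $\Delta^J$. By \eqref{eq:compatible}, it then takes tame values on the boundary as well.
\end{proof}

The use of the projection $\mu$ to force disjoint faces to be transversals is borrowed from the prismatic maps of \cite[\S5]{MW}. In the following proof, it is combined with $r-m-1$ extra vertices, which can raise the height of a point but cannot lower it.

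\begin{proof}[Proof of Proposition \ref{prop:reduction}]
Let $Z$ be a set with $r-m-1$ elements, and put $W=(C\times[r])\sqcup Z$, so that $|W|=(r-1)(m+2)+1$. Given a selector $H$, extend it continuously to $\Delta^{C\times[r]}$ and add a constant to make it positive. Then extend it to $[0,\infty)^{C\times[r]}$ by the rule $H(at)=aH(t)$ for $a\geq0$.

For $t\in[0,\infty)^W$, let $t'$ be its restriction to $C\times[r]$, and set
\[\zeta(t)=\sum_{z\in Z}t_z,\qquad \lambda(t)=H(t')+\zeta(t).\]
The function $\lambda$ is positive away from the origin, so we may define
\[f:\Delta^W\to\R^C,\qquad f(t)=\frac{\mu(t')}{\lambda(t)}.\]

Suppose that $t_1,\ldots,t_r\in\Delta^W$ have pairwise disjoint supports and a common image $y$. The rescaled vectors $u_i=t_i/\lambda(t_i)$ satisfy
\[\mu(u_i')=y,\qquad H(u_i')=1-\zeta(u_i).\]
At most $|Z|$ of the supports meet $Z$, so $\zeta(u_i)=0$ for at least $m+1$ indices $i$. It follows that $y\neq0$, and that the maximum of the numbers $H(u_i')$ is attained at least $m+1$ times.

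Let $J$ be the support of $y$ and $a=\sum_jy_j$. The support of each $u_i'$ meets $\{j\}\times[r]$ if and only if $j\in J$. Since $r$ pairwise disjoint nonempty subsets of $[r]$ are singletons, each of these supports is an element of $V_J$. Thus, the $u_i'/a$ are $r$ points of $K(r,m)$ with pairwise disjoint supports, all in the fiber over $y/a$. This contradicts the assumption that $H$ is a selector.
\end{proof}

\section{Spaces of tame functions}\label{section:tame}

Here we compute the lowest homology group of $X_J$ in terms of skeleta of simplices. Throughout the section, we assume that $m\geq2$, fix $J$, and abbreviate $V=V_J$ and $X=X_J$.

For a nonempty finite set $I$, let $Y^I\subseteq\R^I$ be the space of functions with at most $m$ maximizers.

\begin{lemma}\label{lem:connectivity}
The inclusion $\Delta^I_{m-1}\subseteq Y^I$ is a homotopy equivalence, and the spaces $Y^I$ and $X$ are $(m-2)$-connected.
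\end{lemma}
\begin{proof}
If $|I|\leq m$, then $\Delta^I_{m-1}$ and $Y^I$ are both convex. Otherwise, let $\tau(g)$ be the $(m+1)$st largest value of $g\in Y^I$, counted with multiplicity. The function $\max(g-\tau(g),0)$ is nonzero and is supported on at most $m$ elements. Dividing it by the sum of its values defines a retraction $Y^I\to\Delta^I_{m-1}$. This retraction preserves the set of maximizers, so the straight line homotopy to the identity stays in $Y^I$. The claims about $Y^I$ follow.

The set $X$ is open, since a small perturbation creates no new maximizers. Its complement lies in the set of functions taking some value at least $m+1$ times, which is a finite union of linear subspaces of codimension $m$. General position gives the claim about $X$.
\end{proof}

In particular, $H_m(\R^I,Y^I)\cong H_m(\Delta^I,\Delta^I_{m-1})$ is the group of simplicial $m$-chains of $\Delta^I$ modulo boundaries. We write $[i_0,\ldots,i_m]$ for the class of an oriented simplex, interpreted as zero if two entries coincide.

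\begin{definition}
Let $\cU=\cU_J$ be the collection of nonempty subsets of $V$ that are unions of matchings. The \emph{components} of $U\in\cU$ are the classes of the equivalence relation on $U$ generated by the relation $x\cap x'\neq\varnothing$. We write $I(U)$ for the set of components and $\bar x$ for the component of $x$, and we define
\[a_U:\R^V\to\R^{I(U)},\qquad a_U(h)(i)=\max\{h(x): x\in U,\ \bar x=i\}.\]
\end{definition}

\begin{lemma}\label{lem:components}
Let $U\in\cU$.
\begin{enumerate}
\item The number of elements of a matching $M\subseteq U$ lying in a given component is independent of $M$.
\item The map $a_U$ carries $X$ into $Y^{I(U)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\in I(U)$, let $W_i\subseteq J\times[r]$ be the union of the elements of the component $i$. The sets $W_i$ partition $J\times[r]$. If $M\subseteq U$ is a matching, then the elements of $M$ in the component $i$ partition $W_i$, so there are $|W_i|/|J|$ of them. This proves (1).

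For (2), let $h\in X$. In each component $i$, choose an element $x_i$ with $h(x_i)=a_U(h)(i)$, and choose a matching $M_i\subseteq U$ containing it. Using $M_i$ to partition $W_i$ for each $i$, we obtain a single matching $M\subseteq U$ containing all the $x_i$. If $i$ is a maximizer of $a_U(h)$, then $x_i$ is a maximizer of $h|_M$, so there are at most $m$ such $i$.
\end{proof}

The main result of the section is that these maps detect $H_{m-1}(X)$ exactly. It should be compared with the calculation by Bj\"orner and Welker \cite{BW} of the homology of the space of functions taking no value $m+1$ times, which is a subspace of $X$.

\begin{theorem}\label{thm:homology}
The maps $a_U$ induce an isomorphism
\[H_{m-1}(X)\cong\bigoplus_{U\in\cU}H_{m-1}\big(Y^{I(U)}\big).\]
\end{theorem}

Since $m\geq 2$, it is equivalent to prove the corresponding statement for $H_m(\R^V,X)$ and the groups $H_m(\R^{I(U)},Y^{I(U)})$. We begin by writing down classes in the former.

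Let $S=(x_0,\ldots,x_m)$ be a tuple of distinct elements of $V$, whose underlying set we also call $S$, and let $L\subseteq V\setminus S$. Write $F(L,S)$ for the convex set of functions that are constant on $S$, strictly smaller than this constant on $L$, and strictly larger on $V\setminus(L\cup S)$. Call $h\in F(L,S)$ \emph{generic} if it is injective on $V\setminus S$. For generic $h$ and small $\epsilon>0$, consider the affine simplex
\begin{equation}\label{eq:simplex}
\sigma:\Delta^m\to\R^V,\qquad \sigma(t)=h+\epsilon\sum_{k=0}^mt_k1_{x_k}.
\end{equation}
The function $\sigma(t)$ takes a value $m+1$ times only when $t$ is the barycenter, and then only on $S$. Hence $\sigma$ defines a class
\[[L,S]\in H_m(\R^V,X).\]
Any two generic points are joined by a path in $F(L,S)$ along which no three elements of $V\setminus S$ share a value. As $m\geq2$, moving $h$ along such a path with $\epsilon$ small keeps the boundary of $\sigma$ in $X$. The class $[L,S]$ is therefore independent of $h$ and $\epsilon$. Permuting $S$ multiplies it by the sign of the permutation.

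\begin{lemma}\label{lem:relations}
The classes $[L,S]$ generate $H_m(\R^V,X)$ and satisfy the following relations.
\begin{enumerate}
\item We have $[L,S]=0$ unless $S\subseteq M\subseteq L\cup S$ for some matching $M$.
\item Let $T=(x_0,\ldots,x_{m+1})$ be a tuple of distinct elements of $V\setminus L$, and let $T_k$ be obtained from $T$ by omitting $x_k$. Then
\[\sum_{k=0}^{m+1}(-1)^k\big([L\cup\{x_k\},T_k]-[L,T_k]\big)=0.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Decompose $\R^V$ into relatively open convex cones according to the weak order that a function induces on $V$. The closed set $B=\R^V\setminus X$ is a union of such cones, each of codimension at least $m$. A cone of $B$ of codimension exactly $m$ consists of generic points of some $F(L,S)$. Let $B'$ be the union of the remaining cones of $B$, a closed set of codimension at least $m+1$. By general position, the map
\[H_m(\R^V\setminus B',X)\to H_m(\R^V,X)\]
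is surjective. The set $B\setminus B'$ is a closed submanifold of $\R^V\setminus B'$ of codimension $m$ with convex components. By the Thom isomorphism, the source is generated by small disks transverse to these components, and the simplices \eqref{eq:simplex} are such disks. This proves generation. It also shows that any small oriented $m$-disk transverse to $F(L,S)$ at a generic point represents $\pm[L,S]$. The sign is its intersection number with the subspace of functions constant on $S$, cooriented by the ordering of $S$.

If there is no matching as in (1), then the value of $\sigma$ at the barycenter is tame. Then all of $\sigma$ lies in $X$, and $[L,S]=0$.

For (2), choose $h$ constant on $T$, injective elsewhere, smaller on $L$, and larger on $V\setminus(L\cup T)$. Let $E\subseteq\R^T$ be the $(m+1)$-dimensional space of functions with sum zero, oriented as the tangent space of the ordered simplex $\Delta^T$. Let $\Sigma$ be the boundary of a small round ball centered at $h$ in the affine space $h+E$. Write $\ell_k\subseteq E$ for the line of functions constant on $T_k$.

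The only points of $\Sigma$ taking a value $m+1$ times are the two points of $\Sigma\cap(h+\ell_k)$, for $0\leq k\leq m+1$. One of them is a generic point of $F(L\cup\{x_k\},T_k)$, the other is a generic point of $F(L,T_k)$, and both intersections are transverse. The first lies in the direction from the barycenter of $\Delta^T$ to the barycenter of its $k$th face, so its intersection number is $(-1)^k$. The second has the opposite intersection number, because the projection of $\Sigma$ along $\ell_k$ has opposite local degrees at its two poles. By excision, the class of $\Sigma$ in $H_m(\R^V,X)$ is the sum in (2). This class vanishes, since $\Sigma$ bounds in $\R^V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
We change generators by M\"obius inversion. For an arbitrary subset $U\subseteq V$ containing $S$, put
\[\langle U,S\rangle=\sum_{L\subseteq U\setminus S}(-1)^{|U\setminus S|-|L|}[L,S],\qquad\text{so that}\qquad [L,S]=\sum_{S\subseteq U\subseteq L\cup S}\langle U,S\rangle.\]
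Set $\langle U,S\rangle=0$ if the tuple $S$ has a repeated entry. These classes generate $H_m(\R^V,X)$, are alternating in $S$, and satisfy the following relations:
\begin{enumerate}
\item[(a)] $\langle U,S\rangle=0$ unless $S\subseteq M\subseteq U$ for some matching $M$;
\item[(b)] $\sum_k(-1)^k\langle U,T_k\rangle=0$ for every $T\in U^{m+2}$.
\end{enumerate}
Relation (a) is immediate from Lemma \ref{lem:relations}(1). If $T$ has a repeated entry, then (b) holds by alternation. Otherwise, it follows from Lemma \ref{lem:relations}(2) and the identity
\[\langle U,T_k\rangle=\sum_{L\subseteq U\setminus T}(-1)^{|U\setminus T|-|L|}\big([L\cup\{x_k\},T_k]-[L,T_k]\big).\]

We draw two consequences. First, suppose that some $x\in U$ lies in no matching contained in $U$. Apply (b) to $T=(x,S)$. Every term involving $x$ vanishes by (a), so $\langle U,S\rangle=0$ for all $S$. Thus, only the sets $U\in\cU$ contribute.

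Second, suppose that $U\in\cU$ and that the distinct elements $x,x'\in U$ intersect. Apply (b) to $T=(x,x',x_1,\ldots,x_m)$. No matching contains both $x$ and $x'$, so all but two terms vanish by (a), leaving
\[\langle U,(x,x_1,\ldots,x_m)\rangle=\langle U,(x',x_1,\ldots,x_m)\rangle.\]
It follows that $\langle U,(x_0,\ldots,x_m)\rangle$ depends only on the components $\bar x_0,\ldots,\bar x_m$. In view of (b) and alternation, there is a well-defined homomorphism
\[\iota_U:H_m\big(\R^{I(U)},Y^{I(U)}\big)\to H_m(\R^V,X),\qquad [\bar x_0,\ldots,\bar x_m]\mapsto\langle U,(x_0,\ldots,x_m)\rangle,\]
and the sum $\iota$ of these homomorphisms over $U\in\cU$ is surjective.

It remains to show that the maps $a_U$ provide a left inverse to $\iota$. We claim that, for $U\in\cU$ and $S=(x_0,\ldots,x_m)$,
\begin{equation}\label{eq:detect}
(a_U)_*[L,S]=\begin{cases}[\bar x_0,\ldots,\bar x_m]&\text{if }S\subseteq U\subseteq L\cup S,\\ 0&\text{otherwise.}\end{cases}
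\end{equation}
Let $\sigma$ be as in \eqref{eq:simplex}. If $\sigma(t)|_U$ has more than $m$ maximizers, then its set of maximizers is $S$, which forces $S\subseteq U\subseteq L\cup S$. In the second case of \eqref{eq:detect}, therefore, all of $a_U\circ\sigma$ lies in $Y^{I(U)}$. In the first case, the maximizers of $a_U(\sigma(t))$ are the components $\bar x_k$ for which $t_k$ is largest. If two of the $\bar x_k$ coincide, then $a_U\circ\sigma$ again lies in $Y^{I(U)}$, and both sides vanish. If not, then $a_U(\sigma(t))$ has the same maximizers as $\sum_kt_k1_{\bar x_k}$, and the straight line homotopy between the two is a homotopy of maps of pairs. This proves \eqref{eq:detect}.

Now let $U,U'\in\cU$ and $S\subseteq U'$. If $S\not\subseteq U$, then $(a_U)_*\langle U',S\rangle=0$ by \eqref{eq:detect}. If $S\subseteq U$, then
\[(a_U)_*\langle U',S\rangle=\sum_{U\setminus S\subseteq L\subseteq U'\setminus S}(-1)^{|U'\setminus S|-|L|}\,[\bar x_0,\ldots,\bar x_m],\]
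which is $[\bar x_0,\ldots,\bar x_m]$ if $U=U'$ and zero otherwise. Hence $(a_U)_*\circ\iota_{U'}$ is the identity if $U=U'$ and zero otherwise, as required.
\end{proof}

\section{Proofs of the main results}\label{section:proofs}

We will build the maps $s_J$ of Lemma \ref{lem:family} by induction on $|J|$. By Lemma \ref{lem:connectivity}, the only obstruction arises at the last step, and by Theorem \ref{thm:homology} it may be studied in the spaces $Y^{I(U)}$. We first describe how these spaces vary with $J$.

Let $J'\subseteq J$ be nonempty and $U\in\cU_J$. Then $\rho U\in\cU_{J'}$. If $\rho x$ and $\rho x'$ intersect, then so do $x$ and $x'$, so there is a well-defined surjection
\[\kappa:I(\rho U)\to I(U),\qquad \overline{\rho x}\mapsto\bar x.\]
Define $\kappa_*:\R^{I(\rho U)}\to\R^{I(U)}$ by taking maxima over the fibers of $\kappa$. The maximizers of $\kappa_*g$ are the images of the maximizers of $g$, so $\kappa_*$ carries $Y^{I(\rho U)}$ into $Y^{I(U)}$. These maps are compatible with composition for $J''\subseteq J'\subseteq J$, and
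\begin{equation}\label{eq:natural}
a_U\circ\rho^*=\kappa_*\circ a_{\rho U}.
\end{equation}

Write $\widetilde C_*$ for the augmented singular chain complex, which has $\mathbb{Z}$ in degree $-1$, and put
\[D_J=\bigoplus_{U\in\cU_J}\widetilde C_*\big(Y^{I(U)}\big).\]
For $J'\subseteq J$, define $D_{J'}\to D_J$ by sending $(c_{U'})_{U'}$ to $(\kappa_*c_{\rho U})_U$. This makes $J\mapsto D_J$ a functor on the poset of nonempty subsets of $C$. By \eqref{eq:natural}, the maps $a_U$ define a natural chain map
\[\alpha:\widetilde C_*(X_J)\to D_J.\]
For $m\geq2$, the previous section shows that $D_J$ has no homology in degrees at most $m-2$, and that $\alpha$ induces an isomorphism on $H_{m-1}$.

The arithmetic of $r$ enters only through the next statement, which plays the role of the contractible complex of \cite[\S3]{KW}. Because we face a single obstruction, an integral combination of points with total weight one is enough, as in \"Ozaydin's transfer argument \cite{Oz}.

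\begin{proposition}\label{prop:point}
If $m\geq b(r)$, then there are $0$-chains $z_J\in D_J$, each of whose entries has augmentation $1$, such that $D_{J'}\to D_J$ carries $z_{J'}$ to $z_J$ whenever $J'\subseteq J$.
\end{proposition}
\begin{proof}
Fix $1\leq k\leq b(r)$. Given $U\in\cU_J$, choose a matching $M\subseteq U$. For a subset $A\subseteq M$ with $k$ elements, let $\bar A\subseteq I(U)$ be its set of components. Then $1\leq|\bar A|\leq m$, so $1_{\bar A}$ is a point of $Y^{I(U)}$. Let $z^k_U$ be the formal sum of these $\binom rk$ points.

By Lemma \ref{lem:components}(1), any two matchings in $U$ are related by a bijection preserving components, so the chain $z^k_U$ is independent of $M$. The projection $\rho$ carries $M$ bijectively onto a matching in $\rho U$, and $\kappa_*1_{\overline{\rho A}}=1_{\bar A}$. Hence $\kappa_*z^k_{\rho U}=z^k_U$.

Let $p$ be any prime, and let $q$ be the largest power of $p$ dividing $r$, allowing $q=1$. Then $q\leq b(r)$. As in Wielandt's proof of Sylow's theorem \cite{Wi}, the congruence $(1+t)^r\equiv(1+t^q)^{r/q}$ modulo $p$ gives
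\[\binom rq\equiv\frac rq\not\equiv0\pmod p.\]
Thus, no prime divides all of the numbers $\binom rk$ with $1\leq k\leq b(r)$, and there are integers $n_k$ with $\sum_kn_k\binom rk=1$. We take $z_J=\big(\sum_kn_kz^k_U\big)_U$.
\end{proof}

For $r=6$ and $m=3$, the relevant identity is $\binom61+\binom62-\binom63=1$.

\begin{proof}[Proof of Theorem \ref{thm:selector}, existence]
Suppose that $m\geq b(r)$. If $m\geq r$, then every function is a selector. Otherwise $b(r)<r$, so $r$ has at least two prime divisors, and $m\geq b(r)\geq3$. Each $X_J$ is then simply connected and $(m-2)$-connected, so the Hurewicz map $\pi_{m-1}(X_J)\to H_{m-1}(X_J)$ is an isomorphism.

Using this connectivity, choose inductively maps $s_J:\Delta^J\to X_J$ satisfying \eqref{eq:compatible} for all $J$ with $|J|\leq m$. They assemble to a map $\partial\Delta^C\to X_C$. We will alter those with $|J|=m$, relative to their boundaries, so that this map becomes nullhomotopic.

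Suppose that $J=\{j_0<\cdots<j_n\}$ with $n\geq1$, and that we are given chains $c_{J'}\in D_{J'}$ for the subsets $J'\subseteq J$ with $n$ elements. We write
\[(\delta c)_J=\sum_{l=0}^n(-1)^lc_{J\setminus\{j_l\}}\in D_J,\]
suppressing the maps $D_{J'}\to D_J$, and we use the same notation for chains on the spaces $X_J$. The operator $\delta$ commutes with $\partial$ and $\alpha$, and $\delta\delta=0$. Regard $s_J$ as a singular simplex and put $c_J=\alpha(s_J)$. By \eqref{eq:compatible}, we have $\partial c_J=(\delta c)_J$ for $2\leq|J|\leq m$.

We construct cycles $\gamma_J\in D_J$ of degree $|J|-1$, for $1\leq|J|\leq m$, such that
\begin{equation}\label{eq:gamma}
(\delta\gamma)_J=(\delta c)_J\qquad\text{for }2\leq|J|\leq m+1.
\end{equation}
For $|J|=1$, put $\gamma_J=c_J-z_J$, with $z_J$ as in Proposition \ref{prop:point}. This is a cycle, because both terms have augmentation $1$ in every entry. For $|J|=2$, we have $(\delta z)_J=z_J-z_J=0$, so \eqref{eq:gamma} holds. Suppose next that the cycles have been constructed for sets of size $n<m$, with \eqref{eq:gamma} valid for sets of size $n+1$. These cycles have degree $n-1\leq m-2$, so we may write $\gamma_{J'}=\partial e_{J'}$ for $|J'|=n$. For $|J|=n+1$, put $\gamma_J=c_J-(\delta e)_J$. Then
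\[\partial\gamma_J=(\delta c)_J-(\delta\gamma)_J=0,\]
and \eqref{eq:gamma} holds for sets of size $n+2$ because $\delta\delta e=0$. This completes the construction.

For $|J|=m$, the surjectivity in Theorem \ref{thm:homology} gives a class $\beta_J\in H_{m-1}(X_J)$ with $\alpha_*\beta_J=[\gamma_J]$. This class is spherical, so there is a map $s_J':\Delta^J\to X_J$, equal to $s_J$ on the boundary, such that the cycle $s_J-s_J'$ represents $\beta_J$. The maps $s'_J$ assemble to a map $g:\partial\Delta^C\to X_C$, whose Hurewicz class is represented by $(\delta s')_C$. By \eqref{eq:gamma},
\[\alpha_*[(\delta s')_C]=[(\delta c)_C]-[(\delta\gamma)_C]=0.\]
The injectivity in Theorem \ref{thm:homology} and the Hurewicz theorem now show that $g$ is nullhomotopic. Any extension of $g$ over $\Delta^C$ completes a family as in Lemma \ref{lem:family}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:excess}]
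Note that $N_r(d)$ is the largest number of vertices of a simplex admitting an almost $r$-embedding in $\R^d$; in particular, $N_r(0)=r-1$. Let $b=b(r)<r$. The existence part of Theorem \ref{thm:selector} and Proposition \ref{prop:reduction}, applied with $m=b$, give
\[N_r(b+1)\geq(r-1)(b+2)+1.\]

We pass to higher dimensions by taking joins, following \cite[Lem.~5.2]{BFZ}. Given almost $r$-embeddings $f_1$ and $f_2$ of two simplices in $\R^{d_1}$ and $\R^{d_2}$, define a map on the join of these simplices by
\[at_1+(1-a)t_2\mapsto\big(a,\ af_1(t_1),\ (1-a)f_2(t_2)\big).\]
Any $r$ points with disjoint supports and a common image share the same value of $a$. They contradict the assumption on $f_1$ if $a>0$, and the assumption on $f_2$ if $a=0$. Hence $N_r(d_1+d_2+1)\geq N_r(d_1)+N_r(d_2)$. Writing $d+1=k(b+2)+l$ with $0\leq l<b+2$, we obtain
\[N_r(d)\geq kN_r(b+1)+lN_r(0)\geq(r-1)(d+1)+k.\]
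This is Theorem \ref{thm:excess}. If $d>b$, then $k\geq1$, and Theorem \ref{thm:main} follows.
\end{proof}

\section{Sharpness of the threshold}

It remains to show that there is no selector when $m<b(r)$. As in \cite{KW}, the lower bound comes from a single prime, which we isolate by means of the following observation.

\begin{lemma}\label{lem:divisor}
If $K(r,m)$ admits a selector and $q$ divides $r$, then $K(q,m)$ admits a selector.
\end{lemma}
\begin{proof}
Choose a map $\theta:[r]\to[q]$ whose fibers all have $r/q$ elements, and apply it coordinatewise to obtain maps $\theta:[r]^J\to[q]^J$. Given a family $s_J$ for $K(r,m)$ as in Lemma \ref{lem:family}, put
\[\hat s_J(y)(w)=\max\{s_J(y)(x):\theta x=w\},\qquad w\in[q]^J.\]
The maps $\hat s_J$ satisfy \eqref{eq:compatible}, since $\rho$ carries $\theta^{-1}(w)$ onto $\theta^{-1}(\rho w)$.

To check tameness, fix $y\in\Delta^J$ and a matching $\hat M\subseteq[q]^J$. For each $w\in\hat M$, choose $x_w\in\theta^{-1}(w)$ attaining the maximum above. The set $\theta^{-1}(w)$ is a copy of $[r/q]^J$, so $x_w$ belongs to a collection of $r/q$ pairwise disjoint elements of $\theta^{-1}(w)$. The union of these collections over $w\in\hat M$ is a matching $M\subseteq[r]^J$. If $w$ is a maximizer of $\hat s_J(y)$ on $\hat M$, then $x_w$ is a maximizer of $s_J(y)$ on $M$, so there are at most $m$ such $w$.
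\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selector}, nonexistence]
Suppose that $K(r,m)$ admits a selector and that $m<q=b(r)$. Lemma \ref{lem:divisor} and Proposition \ref{prop:reduction} produce an almost $q$-embedding $\Delta^{(q-1)(m+2)}\to\R^{m+1}$. Since $q$ is a prime power, this contradicts the topological Tverberg theorem \cite{Oz,Vo}.
\end{proof}

\begin{remark}
Theorem \ref{thm:selector} shows that $b(r)+1$ is the lowest dimension that selectors can reach. It places no restriction on other constructions, and we do not know whether the topological Tverberg conjecture holds for $2\leq d\leq b(r)$.
\end{remark}

\end{document}
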